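\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbf Q}
\newcommand{\BC}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\ii}{\mathbf i}
\newcommand{\FM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\HO}{\mathrm H}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
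\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}

\title{Tautological relations in preprojective BPS cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a finite quiver, with loops allowed, and let $\dd$ be a dimension vector. Davison--Hennecart and Schiffmann--Vasserot showed that the affinized BPS cohomology of the preprojective algebra in dimension $\dd$ is a cyclic module over the tautological ring. We determine this module, by giving a closed formula for the ideal of relations. The proof does not assume cyclicity and gives a new proof of it. In particular we obtain the kernel of the Kirwan map of every smooth Nakajima quiver variety. For quivers without loops the answer is Martin's abelianization formula, even in the singular case. We identify the dual of affinized BPS cohomology with an explicitly generated vertex Lie subalgebra of a lattice vertex algebra, and we describe the BPS Lie bracket in our presentation. Finally, we show that generation by the reduced virtual class fails for general $2$-Calabi--Yau categories, which answers a question of Davison and Hennecart.
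\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
McGerty and Nevins \cite{MN} proved that tautological Chern classes generate the cohomology of a smooth Nakajima quiver variety. Davison and Hennecart \cite{DH}, and independently Schiffmann and Vasserot \cite{SV26}, extended this to singular quiver varieties: tautological classes generate the affinized BPS cohomology of a preprojective algebra from the reduced virtual fundamental class. The analogous theorem for symplectic surfaces is in \cite{DHKSV}.

These theorems leave open the relations. In \cite[Corollary~9.2]{DH} they are expressed through the kernel of the Kirwan map of an auxiliary smooth quiver variety, which is not computed. For smooth quiver varieties, Hausel and Proudfoot \cite{HP} described the circle-equivariant kernel by abelianization, assuming that the quiver has no oriented cycles. In the smooth framed case, the cohomology ring has recently been identified with the functions on a fixed scheme in the Coulomb branch \cite{OAI} and, without loops, with the Jucys--Murphy centre of a cyclotomic KLR algebra \cite{HMSW}. The authors of \cite{HMSW} observe that no closed-form presentation of the kernel seems to be known. In a different direction, Jindal and Negu\c t \cite{JN} describe the \emph{equivariant} BPS Lie algebra as a subspace of a shuffle algebra. Their description requires a torus which rescales the symplectic form nontrivially.

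In this paper we compute the relations for all quivers, all dimension vectors and all stability conditions.

\subsection{Main results}
Let $Q$ be a finite quiver with vertex set $Q_0$ and with $n_{ij}$ arrows from $i$ to $j$. Put $m_{ij}=n_{ij}+n_{ji}$. For $\dd\in\N^{Q_0}$ let
\[
 P_\dd=\Q[x_{i,r}:i\in Q_0,\ 1\le r\le d_i],\qquad W=\prod_i\mathfrak S_{d_i},\qquad R_\dd=P_\dd^W,\qquad \Delta_\dd=\prod_i\prod_{r<s}(x_{i,r}-x_{i,s}).
\]
For a King stability parameter $\theta$ with $\theta\cdot\dd=0$, let $\FM^\theta_\dd$ be the stack of $\theta$-semistable $\dd$-dimensional modules over the preprojective algebra $\Pi_Q$. The ring $R_\dd$ acts on its Borel--Moore homology, the $x_{i,r}$ being the Chern roots of the universal bundle $\CV_i$. We write $v_\dd^\theta$ for the reduced virtual fundamental class and $\gh^\theta_\dd$ for the affinized BPS cohomology. We omit $\theta$ when it is zero.

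A \emph{word} of content $\dd$ is a sequence $\ii=(i_1,\dots,i_n)$ of vertices in which each $i$ occurs $d_i$ times. Given a word, we rename the variables of $P_\dd$ as $x_1,\dots,x_n$, in such a way that $x_a$ belongs to the vertex $i_a$. Set
\begin{equation}\label{eq:pi}
 \pi_b=\prod_{a<b}(x_b-x_a)^{m_{i_ai_b}},\qquad
 N_\ii=\Delta_\dd^2\Big/\prod_{\substack{a:\ i_a=i_{a+1}\\ \text{carries a loop}}}(x_{a+1}-x_a).
\end{equation}
Both are polynomials. We define an ideal of $R_\dd$ by
\begin{equation}\label{eq:I}
 I_\dd=\bigl\{f\in R_\dd:\ N_\ii f\in(\pi_2,\dots,\pi_n)\subseteq P_\dd\ \text{ for every word $\ii$ of content $\dd$}\bigr\}.
\end{equation}
Since $\pi_b$ is monic in $x_b$, each condition is tested by successive Euclidean divisions.

\begin{theorem}\label{thm:main}
For every quiver $Q$, every $\dd\ne0$ and every $\theta$ with $\theta\cdot\dd=0$, the map $f\mapsto f\cap v^\theta_\dd$ induces an isomorphism
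\[
 R_\dd/I_\dd\xrightarrow{\ \sim\ }\gh^\theta_\dd .
\]
\end{theorem}

The surjectivity is \cite[Theorem~1.1]{DH}. We use neither that theorem nor \cite{MN}.

Without loops the ideal takes a simpler form. Let $Q^{\rm ab}$ be the quiver with vertices $(i,r)$, $1\le r\le d_i$, and with $n_{ij}$ arrows from each $(i,r)$ to each $(j,s)$. Let $J_\dd\subseteq P_\dd$ be generated by the \emph{cut polynomials}
\[
 \prod_{(i,r)\in T,\ (j,s)\notin T}(x_{i,r}-x_{j,s})^{m_{ij}},\qquad \varnothing\ne T\subsetneq Q_0^{\rm ab}.
\]

\begin{corollary}\label{cor:martin}
If $Q$ has no loops, then $I_\dd=\{f\in R_\dd:\Delta_\dd^2f\in J_\dd\}$. Thus
\[
 \gh^\theta_\dd\cong(P_\dd/J_\dd)^W/\Ann(\Delta_\dd^2).
\]
\end{corollary}

This has exactly the shape of Martin's formula for compact symplectic quotients \cite{Mar}, and in contrast with \cite{HP} it involves no equivariant parameter. The hypothesis is needed: for the Jordan quiver and $\dd=2$ the right side is zero and the left side is not.

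\begin{corollary}\label{cor:nakajima}
Let $Q$ be any quiver, and let $\CN(\dd,\mathbf w)$ be the Nakajima quiver variety with framing $\mathbf w$ and generic stability. The Kirwan map $R_\dd\to\HO^*(\CN(\dd,\mathbf w),\Q)$ is surjective. Its kernel consists of those $f$ for which
\[
 N_\ii f\in\bigl(x_b^{w_{i_b}}\pi_b:1\le b\le n\bigr)\quad\text{for every word $\ii$ of content $\dd$.}
\]
\end{corollary}

Without loops, this corollary is closely related to Nakajima's theorem that Hecke operators generate the homology of the core \cite{Nak,HMSW}. With loops the simple Hecke operators do not suffice, and this accounts for the denominator in $N_\ii$.

Let $\chi(\dd,\ee)=\sum_{i,j}(\delta_{ij}-n_{ij})d_ie_j$ be the Euler form, let $p_Q(\dd)=1-\chi(\dd,\dd)$, and let $A_{Q,\dd}(q)$ be the Kac polynomial.

\begin{corollary}\label{cor:monotone}
For all $\dd\neq0$ and $k$, the coefficient of $q^{p_Q(\dd)-k}$ in $A_{Q,\dd}(q)$ does not decrease when an arrow is added to $Q$.
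\end{corollary}

\subsection{Vertex Lie algebras and the Lie bracket}\label{sec:introLie}
A \emph{coloured set} is a finite set $S$ with a map $S\to Q_0$, $s\mapsto i_s$. Its \emph{type} is the vector of cardinalities of the fibres. For variables $x_S=(x_s)_{s\in S}$ put
\[
 K(x_S)=\prod_{s\ne t}(x_t-x_s)^{\delta_{i_si_t}-n_{i_si_t}},\qquad\text{and put}\qquad \varpi(z_1,\dots,z_n)=\prod_{a=1}^{n-1}\frac1{z_{a+1}-z_a}.
\]
We write $\Res_x$ for the coefficient of $x^{-1}$ in the expansion at $x=\infty$. The sum of graded duals $\mathbf V=\bigoplus_\dd R_\dd^\vee$ is the vertex subalgebra generated by the simple root vectors $e^{\alpha_i}$ in the vertex algebra of the root lattice of $Q$ (see \S\ref{sec:VA}). For $i\in Q_0$ and $n\ge1$ define $\ell_{i,n}\in R_{n\alpha_i}^\vee$ by
\begin{equation}\label{eq:ell}
 \ell_{i,n}(f)=\Res_{z_2}\cdots\Res_{z_n}\bigl(f(z)K(z)\varpi(z_1,\dots,z_n)\bigr)\big|_{z_1=0},
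\end{equation}
where all $z_a$ have colour $i$. Then $\ell_{i,1}=e^{\alpha_i}$. If $i$ has no loop, then $K\varpi$ is a polynomial, so $\ell_{i,n}=0$ for $n\ge2$. Let $\CC\subseteq\mathbf V$ be the vertex Lie subalgebra generated by the $\ell_{i,n}$.

\begin{theorem}\label{thm:vertex}
The graded dual of $\gh_\dd=R_\dd/I_\dd$ is $\CC_\dd$. In particular
\[
 \Hilb(\CC_\dd)=\frac{t^{p_Q(\dd)}A_{Q,\dd}(t^{-1})}{1-t}.
\]
\end{theorem}

Thus the Kac polynomials of a quiver without loops give the character of the vertex Lie algebra generated by the $e^{\alpha_i}$. The model for this statement is the theorem of Dotsenko and Mozgovoy \cite{DoM} for symmetric quivers without potential, where free vertex Lie algebras appear.

The problem of identifying the Lie bracket in the tautological presentation is raised in \cite[\S9.4]{DH}. For a coloured set $S$ let $\CO_S=\Q[x_s,y_s,(x_s-x_t)^{-1}]$, with the zastava Poisson bracket (compare \cite{FKMM})
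\begin{equation}\label{eq:poisson}
 \{x_s,x_t\}=0,\qquad\{y_s,x_t\}=\delta_{st}y_s,\qquad\{y_s,y_t\}=(2\delta_{i_si_t}-m_{i_si_t})\frac{y_sy_t}{x_t-x_s}\quad(s\ne t).
\end{equation}
For $f\in R_\dd$ define $M_f=(M_f^S)_S\in\prod_S\CO_S$ by
\[
 M_f^S=\sum_{T\subseteq S\text{ of type }\dd}f(x_T)K(x_T)\,y_T,\qquad y_T=\prod_{s\in T}y_s.
\]
Let $\CZ$ be the algebra generated by all $M_f$, and let $\fm\subset\CZ$ be the ideal generated by those with $\dd\ne0$.

\begin{theorem}\label{thm:bracket}
The algebra $\CZ$ is a polynomial algebra and is closed under the Poisson bracket. The rule $f\cap v_\dd\mapsto M_f$ defines an isomorphism of Lie algebras $\bigoplus_{\dd\ne0}\gh_\dd\cong\fm/\fm^2$.
\end{theorem}

\subsection{Strategy of the proof}
We first pair the reduced virtual class with compact cycles of flags in a framed quiver variety. This shows that $\Ann(v_\dd)\subseteq I_\dd$. A contour computation gives $\CC_\dd\subseteq I_\dd^\perp$. Hence
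\[
 \Hilb(\CC_\dd)\le\Hilb(R_\dd/I_\dd)\le\Hilb(R_\dd/\Ann(v_\dd)),
\]
and the last term is bounded by the known size of $\gh_\dd$. It remains to show that $\CC$ is large. The main step is to extend the modes of the $\ell_{i,n}$ to derivations of $\CZ$ which have no common kernel beyond the constants. The PBW theorem then bounds $\CZ$ above by the symmetric algebra on $\CC$. On the other hand, leading terms bound $\CZ$ below by Hua's series for Kac polynomials. These bounds force equality everywhere.

The $M_f$ are the dressed minuscule monopole operators of \cite{BFN}, in rescaled coordinates. Muthiah and Weekes \cite{MW} relate limits of quantized zastavas to Hua's formula. Jindal and Negu\c t \cite{JN} show that quantizations of the $M_f$ generate the loop-nilpotent Hall algebra, which is supercommutative at $\hbar=0$. Our lower bound is an elementary form of the leading-term argument used in this circle of ideas. Flag cycles with consecutive differences in the denominator come from Negu\c t's work on the Jordan quiver \cite{Neg}.

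\subsection{Contents of the paper}
Section~\ref{sec:prelim} lists the results that we quote. Sections~\ref{sec:flags}, \ref{sec:vertex} and \ref{sec:zastava} prove the inequalities above, and Section~\ref{sec:proof} combines them. Section~\ref{sec:bracket} treats the Lie bracket. In Section~\ref{sec:2CY} we give a negative answer to the generation question for $2$-Calabi--Yau categories of \cite[\S11.6]{DH}; see Theorem~\ref{thm:counter}.

All (co)homology has rational coefficients. We describe $I_\dd$ by a closed formula and by its inverse system, but we do not give a minimal set of generators.

\section{Preprojective stacks and iterated residues}\label{sec:prelim}

\subsection{The reduced virtual class and BPS cohomology}
Let $\overline Q$ be the doubled quiver, which has $m_{ij}$ arrows from $i$ to $j$. Let $V_\dd$ be its representation space, and let $G_\dd=\prod_i\mathrm{GL}_{d_i}$. The moment map $\mu=\sum_a[a,a^*]$ takes values in the subspace $\mathfrak{gl}^0_\dd\subset\mathfrak{gl}_\dd$ of total trace zero. We have $\FM_\dd=[\mu^{-1}(0)/G_\dd]$. The class $v_\dd$ is the localized top Chern class of $\mu$, regarded as a section of the bundle with fibre $\mathfrak{gl}_\dd^0$ on $[V_\dd/G_\dd]$.

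Let $\CA=\bigoplus_\dd\HO^{\rm BM}_*(\FM_\dd)$ be the cohomological Hall algebra, with $\CA^k_\dd=\HO^{\rm BM}_{-k-2\chi(\dd,\dd)}(\FM_\dd)$. The class $v_\dd$ has degree $-2p_Q(\dd)$. In Hilbert series, Chern roots have degree one, and graded duals keep their degrees.

\begin{theorem}\label{thm:quoted}
The following statements hold.
\begin{enumerate}
\item $R_\dd\cap v_\dd\subseteq\gh_\dd$ \textup{\cite[Proposition~4.6]{DH}}.
\item $\gh_\dd$ lies in even degrees, and $\sum_k\dim\gh_\dd^{2k}\,t^k=A_{Q,\dd}(t^{-1})/(1-t)$ \textup{\cite{Dav}, \cite[\S3.4]{DH}}.
\item $\gh=\bigoplus_{\dd\ne0}\gh_\dd$ is a Lie subalgebra of $\CA$, and ordered monomials in a basis of $\gh$ form a basis of $\CA$ \textup{\cite{DM}, \cite[\S\S3.2--3.3]{DH}}.
\item Restriction is an isomorphism $\gh_\dd\to\gh_\dd^\theta$ sending $f\cap v_\dd$ to $f\cap v_\dd^\theta$ \textup{(Toda; \cite[Corollary~3.4, Lemma~4.7]{DH})}.
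\item If all points of $\FM^\theta_\dd$ are stable, then this stack is smooth, $v_\dd^\theta$ is its fundamental class, and $\gh^\theta_\dd$ is its whole Borel--Moore homology \textup{\cite[Lemma~4.4, \S9.3]{DH}}.
\end{enumerate}
\end{theorem}

Let $\Exp$ be the plethystic exponential, which sends the character of a graded space to that of its symmetric algebra. Put
\[
 \mathbb A=\frac t{1-t}\sum_{\dd\ne0}A_{Q,\dd}(t^{-1})X^\dd .
\]
Hua's formula \cite{Hua} states that
\begin{equation}\label{eq:hua}
 \Exp(\mathbb A)=\sum_{\dd^1\ge\dd^2\ge\cdots}\ \prod_{k\ge1}t^{\chi(\dd^k,\dd^k)}X^{\dd^k}\Hilb(R_{\dd^k-\dd^{k+1}}),
\end{equation}
where the sum is over decreasing sequences in $\N^{Q_0}$ which are eventually zero.

\subsection{The residue criterion}
For a word $\ii$ and $h\in P_\dd$ put
\[
 \Omega_\ii=\frac{N_\ii}{\pi_2\cdots\pi_n}=\pm K(x)\Big/\prod_{\substack{a:\ i_a=i_{a+1}\\ \text{carries a loop}}}(x_{a+1}-x_a),\qquad
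 \rho_\ii(h)=\Res_{x_2}\cdots\Res_{x_n}(h\,\Omega_\ii)\in\Q[x_1].
\]
In an iterated residue, the rightmost one is taken first.

\begin{lemma}\label{lem:residue}
We have $N_\ii f\in(\pi_2,\dots,\pi_n)$ if and only if $\rho_\ii(fg)=0$ for all $g\in P_\dd$.
\end{lemma}
\begin{proof}
Put $B_b=\Q[x_1,\dots,x_b]/(\pi_2,\dots,\pi_b)=B_{b-1}[x_b]/(\pi_b)$. Since $\pi_b$ is monic, $h\mapsto\Res_{x_b}(h/\pi_b)$ is a $B_{b-1}$-linear map $B_b\to B_{b-1}$. If it kills $x_b^kh$ for all $k\geq0$, then $h/\pi_b$ is a polynomial, so $h=0$ in $B_b$. It therefore sends nonzero ideals to nonzero ideals. So does the composite $B_n\to B_1=\Q[x_1]$, which sends $N_\ii h$ to $\rho_\ii(h)$.
\end{proof}

Consequently $I_\dd^\perp\subseteq R_\dd^\vee$ is spanned by the functionals
\begin{equation}\label{eq:xi}
 \xi_{\ii,g}(f)=\Res_{x_1}\cdots\Res_{x_n}(fg\,\Omega_\ii),\qquad g\in P_\dd[x_1^{-1}].
\end{equation}

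\section{Flag cycles in framed quiver varieties}\label{sec:flags}

\subsection{Framing by one vector}
Fix a vertex $i$ with $d_i>0$. Let $U$ be the moduli space of pairs $(E,e)$, where $E$ is a $\dd$-dimensional representation of $\overline Q$ and $e\in E_i$ generates $E$. It is a smooth variety. Let $Z\subseteq U$ be the zero scheme of $\mu$.

\begin{lemma}\label{lem:framing}
If $f\cap v_\dd=0$, then $f\,c_{d_i-1}(\CV_i)=0$ in $\HO^*(Z)$.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the bundle on $U$ with fibre $\mathfrak{gl}^0_\dd$. The bundle $\mathcal J=(\CV_i/\CO e)^\vee$ has rank $d_i-1$ and is a subbundle of $\mathcal G$ through $j\mapsto e\otimes j$. Let $\CN\subseteq U$ be the zero scheme of the section of $\mathcal G/\mathcal J$ induced by $\mu$. It is the quiver variety of triples $(E,e,j)$ with $j\in E_i^\vee$ and $\mu+e\otimes j=0$, since this equation forces $j(e)=0$.

An element of $\mathfrak{gl}_\dd$ orthogonal to the image of the differential of $\mu+e\otimes j$ commutes with all arrows and kills $e$. It is therefore zero. Hence $\CN$ is smooth of the expected codimension in $U$.

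The map $Z\to\FM_\dd$ is smooth, and $v_\dd$ pulls back to the localized top Chern class $v_Z$ of the section $\mu$ of $\mathcal G$. Factor the zero section as $U\subset\mathcal J\subset\mathcal G$. By functoriality of refined Gysin maps \cite[Theorem~6.5]{Ful}, $v_Z$ is also the localized top Chern class of the section $\mu|_\CN$ of $\mathcal J|_\CN$. Its pushforward to $\CN$ is thus
\[
 c_{d_i-1}(\mathcal J)\cap[\CN]=\pm c_{d_i-1}(\CV_i)\cap[\CN].
\]
If $f\cap v_\dd=0$, then $f\cap v_Z=0$. The projection formula and Poincar\'e duality give $f\,c_{d_i-1}(\CV_i)=0$ in $\HO^*(\CN)$. We restrict this equality to $Z$.
\end{proof}

\subsection{A tower of projective bundles}
\begin{lemma}\label{lem:tower}
Let $h\in R_\dd$ vanish in $\HO^*(Z)$. For every word $\ii$ of content $\dd$ and every $g\in P_\dd$,
\[
 \Res_{x_1}\cdots\Res_{x_n}\frac{hg\,\Omega_\ii}{\prod_{b:\,i_b=i}x_b}=0.
\]
\end{lemma}
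\begin{proof}
Let $F_b$ parametrise chains of surjections $E^b\to\dots\to E^0=0$ of representations of $\overline Q$, together with a generator $e\in E^b_i$, such that $\mathcal L_a=\ker(E^a\to E^{a-1})$ is a line at the vertex $i_a$ killed by all arrows.

Put $j=i_b$. On $F_{b-1}$, the generator and the arrows give a surjection
\[
 \mathcal H=\CO^{\oplus\delta_{ij}}\oplus\bigoplus_k(E^{b-1}_k)^{\oplus m_{kj}}\longrightarrow E^{b-1}_j .
\]
Let $\mathcal K$ be its kernel. For any extension $E^b$ of the chain, this map lifts to a surjection onto $E^b_j$, because the arrows kill $\mathcal L_b$. Thus $\mathcal L_b$ is a quotient of $\mathcal K$. Conversely, dividing $\mathcal H$ by a hyperplane of $\mathcal K$ defines a nilpotent representation $E^b$. It is spanned by $e$ and the images of the arrows, so it is generated by $e$. Hence $F_b\to F_{b-1}$ is the projective bundle of quotient lines of $\mathcal K$, and $F_n$ is smooth and projective, possibly empty.

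Put $x_a=c_1(\mathcal L_a)$. The projective bundle formula says that pushforward along $F_b\to F_{b-1}$ is
\[
 \phi\longmapsto\Res_{x_b}\Bigl(\phi\cdot\frac{\prod_{a<b,\ i_a=i_b}(x_b-x_a)}{x_b^{\delta_{i,i_b}}\,\pi_b}\Bigr).
\]

Each arrow lowers the filtration of $E^n$ by the kernels $\ker(E^n\to E^a)$ by at least one step. So $\mu$ is a section of the bundle $\mathcal E$ of vertex-preserving endomorphisms which lower it by at least \emph{two} steps. The Chern roots of $\mathcal E$ are the $x_b-x_a$ with $b\ge a+2$ and $i_a=i_b$. The class $c_{\rm top}(\mathcal E)\cap[F_n]$ is pushed forward from the zero locus of $\mu$, and this locus maps to $Z$. Therefore
\[
 0=\int_{F_n}hg\,c_{\rm top}(\mathcal E)
 =\Res_{x_1}\cdots\Res_{x_n}\frac{hg\,\Delta_\dd^2}{\pi_2\cdots\pi_n\,\prod_{i_a=i_{a+1}}(x_{a+1}-x_a)\,\prod_{i_b=i}x_b}.
\]
Since $g$ is arbitrary, we may multiply it by the factors $x_{a+1}-x_a$ which belong to vertices without loops.
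\end{proof}

\subsection{The annihilator of the reduced virtual class}
\begin{proposition}\label{prop:ann}
We have $\Ann(v_\dd)\subseteq I_\dd$.
\end{proposition}
\begin{proof}
Let $f\cap v_\dd=0$, let $\ii$ be a word, and take $i=i_1$. Apply Lemma~\ref{lem:tower} to $h=f\,c_{d_i-1}(\CV_i)$, as Lemma~\ref{lem:framing} allows. We obtain
\[
 \sum_{b:\,i_b=i}\Res_{x_1}\cdots\Res_{x_n}\frac{fg\,\Omega_\ii}{x_b}=0.
\]
For $b>1$, the residues in $x_n,\dots,x_2$ produce a polynomial in $x_1$, so the term vanishes. The remaining term gives $\rho_\ii(fg)(0)=0$.

The scalars in $G_\dd$ act trivially on $V_\dd$ and $\mathfrak{gl}_\dd^0$. Change of groups along the multiplication $G_\dd\times\Gm\to G_\dd$ therefore sends $f\cap v_\dd$ to $f(x+u)\cap v_\dd\in\HO^{\rm BM}_*(\FM_\dd)[u]$. So $f(x+c)\in\Ann(v_\dd)$ for every $c\in\Q$. Since $\Omega_\ii$ is translation invariant, the first paragraph applied to $f(x+c)$ and $g(x+c)$ gives $\rho_\ii(fg)(c)=0$. Now use Lemma~\ref{lem:residue}.
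\end{proof}

\section{The vertex Lie algebra of a quiver}\label{sec:vertex}

\subsection{The vertex algebra}\label{sec:VA}
For two coloured sets of variables put $K(x';x'')=K(x'\sqcup x'')/(K(x')K(x''))$. This is multiplicative in each argument, and $K(x';x'')=K(x'';x')$. Following Joyce \cite{Joy} and Dotsenko--Mozgovoy \cite{DoM}, define on $\mathbf V=\bigoplus_\dd R^\vee_\dd$
\[
 \langle Y(a,z)b,f\rangle=\bigl\langle a\otimes b,\ f(x'+z,x'')K(x'+z;x'')\bigr\rangle,\qquad Y(a,z)=\sum_{m\in\Z} a_{(m)}z^{-m-1},
\]
where we expand at $z=\infty$. The vacuum is $\mathbf 1\in R_0^\vee$, and the translation operator $\partial$ is the transpose of $\sum\partial/\partial x_{i,r}$.

The vacuum and translation axioms are immediate. The series $\langle Y(a,z)Y(b,w)c,f\rangle$ and $\langle Y(b,w)Y(a,z)c,f\rangle$ are expansions of the same element of $\Q[z^{\pm1},w^{\pm1},(z-w)^{-1}]$, whose pole order along $z=w$ is bounded in terms of $a$ and $b$. This is locality, so $\mathbf V$ is a vertex algebra.

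If $e^{\alpha_i}\in R^\vee_{\alpha_i}$ denotes evaluation at zero, then
\[
 \langle Y(e^{\alpha_{i_1}},z_1)\cdots Y(e^{\alpha_{i_n}},z_n)\mathbf 1,f\rangle=K(z)f(z).
\]
So these elements generate $\mathbf V$. The same formula holds in the vertex algebra of the lattice $\Z^{Q_0}$ with form $2\delta_{ij}-m_{ij}$ and cocycle $(-1)^\chi$, once the Fock space is identified with the graded dual of the ring of power sums. This is the embedding used in \S\ref{sec:introLie}.

We use the standard identities of vertex algebras \cite{Kac}, in particular
\begin{equation}\label{eq:comm}
 [a_{(m)},b_{(k)}]=\sum_{j\ge0}\binom mj(a_{(j)}b)_{(m+k-j)},\qquad[\partial,a_{(m)}]=-m\,a_{(m-1)}.
\end{equation}
By definition, $\CC$ is the smallest subspace which contains the $\ell_{i,n}$ and is closed under $\partial$ and the products $a_{(m)}b$ with $m\ge0$. By \eqref{eq:comm}, the nonnegative modes of its elements are Lie polynomials in the nonnegative modes of the generators. So $\CC$ is spanned by the elements
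\begin{equation}\label{eq:span}
 \partial^k\,\ell^r_{(m_r)}\cdots\ell^2_{(m_2)}\ell^1,\qquad k,m_2,\dots,m_r\ge0,
\end{equation}
where each $\ell^j$ is one of the $\ell_{i,n}$.

\subsection{Modes of the generators}
The transpose of $Y(\ell_{i,n},z)$ sends $f\in R_{\dd+n\alpha_i}$ to the expansion at $z=\infty$ of the rational function
\begin{equation}\label{eq:Lambda}
 (\Lambda_{i,n}(z)f)(x)=\ell_{i,n}\bigl(f(z+u,x)K(z+u;x)\bigr).
\end{equation}
Here $\ell_{i,n}$ is applied to the Taylor expansion in $u=(u_1,\dots,u_n)$.

\begin{lemma}\label{lem:contour}
Put $\Phi(w)=f(w,x)K(w)K(w;x)$, where $w=(w_1,\dots,w_n)$ has colour $i$. For $m\ge0$,
\[
 \Res_z\bigl(z^m\Lambda_{i,n}(z)f\bigr)=\Res_{w_1}\cdots\Res_{w_n}\bigl((w_1^m+\dots+w_n^m)\,\Phi(w)\,\varpi(w_1,\dots,w_n)\bigr).
\]
\end{lemma}
\begin{proof}
We use the Kleiss--Kuijf identity: for sequences of variables $u$ and $u'$,
\begin{equation}\label{eq:KK}
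 \sum_{\sigma\text{ a shuffle of }u,u'}\varpi(z,\sigma)=\varpi(z,u)\,\varpi(z,u').
\end{equation}
It follows by induction, on separating the two possible first letters of $\sigma$, from
\[
 \frac1{(u_1-z)(u'_1-u_1)}+\frac1{(u'_1-z)(u_1-u'_1)}=\frac1{(u_1-z)(u'_1-z)}.
\]

By \eqref{eq:ell} and \eqref{eq:Lambda}, $\Lambda_{i,n}(z_1)f$ is obtained from $\Phi(z_1,\dots,z_n)\varpi(z_1,\dots,z_n)$ by taking, for $b=n,\dots,2$, the sum of the residues at $z_b=z_1,\dots,z_{b-1}$. The only other poles are at the entries of $x$, which we take to be complex numbers of modulus less than $1/n$. Hence the left side of the lemma is the integral of $z_1^m\Phi\varpi\prod_b dz_b/(2\pi\sqrt{-1})$ over
\[
 \{|z_1|=1\}\times\prod_{b=2}^n\bigl(\{|z_b|=b\}-\{|z_b|=1/b\}\bigr).
\]
Expand this product, and consider the terms with $k-1$ small circles. They have sign $(-1)^{k-1}$. In each of them, rename the variables $w_1,\dots,w_n$ by increasing modulus. The integral then becomes $\Res_{w_1}\cdots\Res_{w_n}$, and $\Phi$ is unchanged because it is symmetric. We have $z_1=w_k$, and $(z_2,\dots,z_n)$ runs once through the shuffles of $(w_{k-1},\dots,w_1)$ and $(w_{k+1},\dots,w_n)$. By \eqref{eq:KK}, the factors $\varpi$ add up to $(-1)^{k-1}\varpi(w_1,\dots,w_n)$. Summing over $k$ gives the right side.
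\end{proof}

\begin{proposition}\label{prop:C}
We have $\CC_\dd\subseteq I_\dd^\perp$.
\end{proposition}
\begin{proof}
A nonzero generator $\ell_{i,n}$ has $n=1$ or a loop at $i$, so it equals $\pm\xi_{(i,\dots,i),\,1/x_1}$. By Lemma~\ref{lem:contour}, its nonnegative modes send each $\xi_{\ii,g}$ to some $\xi_{\ii',g'}$, where $\ii'$ is $\ii$ followed by $n$ copies of $i$. Indeed, a possible additional denominator of $\Omega_{\ii'}$ at the junction of the two words can be cancelled by $g'$. Finally $I_\dd$ is translation invariant, so $I_\dd^\perp$ is stable under $\partial$. Thus $I_\dd^\perp$ contains the elements \eqref{eq:span} of degree $\dd$.
\end{proof}

\section{The zastava algebra and its derivations}\label{sec:zastava}
We give $x_s$ the bidegree $(0,1)$ and $y_s$ the bidegree $(\alpha_{i_s},1-n_{i_si_s})$ in $\N^{Q_0}\times\Z$. If $f\in R_\dd$ has degree $k$, then $M_f$ has bidegree $(\dd,k+\chi(\dd,\dd))$. The bigraded pieces of $\CZ$ are therefore finite-dimensional. We write $\ch\CZ$ for its character in the variables $X^\dd$ and $t$. Inequalities between series are coefficientwise.

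\subsection{The lower bound}
\begin{lemma}\label{lem:lower}
We have $\ch\CZ\ge\Exp(\mathbb A)$.
\end{lemma}
\begin{proof}
For a sequence $\dd^\bullet$ as in \eqref{eq:hua}, choose coloured sets $S=T_1\supseteq T_2\supseteq\cdots$ of types $\dd^1,\dd^2,\dots$. Let $c_{\dd^\bullet}(F)$ be the coefficient of $\prod_ky_{T_k}$ in $F^S$.

Let $\ee^\bullet$ be another such sequence, and let $F=\prod_kM_{f_k}$ with $f_k\in R_{\ee^k}$. A contribution to $c_{\dd^\bullet}(F)$ is given by subsets $T'_k$ of types $\ee^k$ with $\prod y_{T'_k}=\prod y_{T_k}$. A point of exponent $\nu$ in this monomial lies in at most $\min(\nu,r)$ of $T'_1,\dots,T'_r$, and in exactly that many of $T_1,\dots,T_r$. Hence $\ee^1+\dots+\ee^r\le\dd^1+\dots+\dd^r$ for all $r$. If $\ee^\bullet=\dd^\bullet$, it follows that $T'_k=T_k$ for all $k$, and
\[
 c_{\dd^\bullet}(F)=\prod_kf_k(x_{T_k})\cdot\prod_kK(x_{T_k}).
\]
Power sums in $x_{T_k\setminus T_{k+1}}$ are differences of power sums in $x_{T_k}$ and $x_{T_{k+1}}$. So the products $\prod_kf_k(x_{T_k})$ span $\bigotimes_kR_{\dd^k-\dd^{k+1}}$. For each $\dd^\bullet$, choose homogeneous products which form a basis of this space. By triangularity, the corresponding elements $F$ are linearly independent. They are counted by the right side of \eqref{eq:hua}.
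\end{proof}

\subsection{A quasi-shuffle identity}
Consider finite sequences $w=((r_1,q_1),\dots,(r_k,q_k))$ of letters in the semigroup $\Z\times\Z_{>0}$. Their linear span carries the quasi-shuffle product \cite{Hof}. Its unit is the empty sequence, and for letters $a,a'$,
\begin{equation}\label{eq:qsh}
 aw*a'w'=a(w*a'w')+a'(aw*w')+(a+a')(w*w').
\end{equation}
Put $|w|=\sum r_b$, and write $[\,\cdot\,]$ for the indicator of a condition. Define linear forms
\[
 \psi(w)=(-1)^k[\,r_b+\dots+r_k\ge0\text{ for all }b\,],\qquad\psi_0(w)=[\,|w|=0\,]\,\psi(w),\qquad\lambda(w)=q_1\psi_0(w),
\]
with $\lambda(\varnothing)=0$.

\begin{lemma}\label{lem:qsh}
If the letters $a=(r,q)$ and $a'=(r',q')$ satisfy $r,r'\ge0$, then $\lambda(aw*a'w')=0$ for all $w,w'$.
\end{lemma}
\begin{proof}
We first show that $\psi$ is multiplicative, by the usual Rota--Baxter argument. For arbitrary letters put $s=|aw|$ and $s'=|a'w'|$. We have $\psi(aw)=-[s\ge0]\psi(w)$. By \eqref{eq:qsh} and induction on the total length,
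\[
 \psi(aw*a'w')=[s+s'\ge0]\bigl([s\ge0]+[s'\ge0]-1\bigr)\psi(w)\psi(w').
\]
The coefficient equals $[s\ge0][s'\ge0]$, so this is $\psi(aw)\psi(a'w')$. Since $\psi(w)\ne0$ implies $|w|\ge0$, the form $\psi_0$ is multiplicative too.

If $r\ge0$, then $\psi_0(aw)=-[r=0]\psi_0(w)$ for all $w$. Hence, if $r,r'\geq0$, the values of $\lambda$ on the three terms of \eqref{eq:qsh} are $\psi_0(aw)\psi_0(a'w')$ multiplied by $q$, $q'$ and $-(q+q')$ respectively.
\end{proof}

\subsection{The derivations}
Fix $i$ and $n\geq1$. Let $F\in\CZ$ and let $S$ be a coloured set. Adjoin to $S$ new points $1,\dots,k$ of colour $i$, with coordinates $(x_b,y_b)=(z+u_b,\eta_b)$. Expand the corresponding component of $F$ in the region
\[
 |u_1|\ll\dots\ll|u_k|\ll|z-x_s|\qquad(s\in S).
\]
For $w$ as above, let $F_w\in\CO_S[z,(z-x_s)^{-1}]$ be the coefficient of $\prod_bu_b^{r_b}\eta_b^{q_b}$. In particular $F_\varnothing=F^S$.

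Negative powers of the $u_b$ come only from the expansions $(u_b-u_a)^{-1}=\sum_{j\ge0}u_a^ju_b^{-j-1}$ with $a<b$. Hence there is a constant $N$, depending on $F$, such that
\begin{equation}\label{eq:support}
 F_w\ne0\quad\Longrightarrow\quad r_1\ge0\ \text{ and }\ r_1+\dots+r_b\ge-N\text{ for all }b.
\end{equation}
If $\lambda(w)\ne0$, all the initial sums $r_1+\dots+r_b$ are nonpositive. The following sum is therefore finite:
\[
 (D_{i,n}(z)F)^S=(-1)^n\sum_{w:\ q_1+\dots+q_k=n}\lambda(w)F_w .
\]
Let $D_{i,n,m}F$ be the coefficient of $z^{-m-1}$ in its expansion at $z=\infty$.

\begin{proposition}\label{prop:der}
\begin{enumerate}
\item Each $D_{i,n,m}$ is a homogeneous derivation of $\CZ$. It sends $M_f$ to $M_{f'}$, where $f\mapsto f'$ is the transpose of $(\ell_{i,n})_{(m)}$.
\item A homogeneous element of $\CZ$ which is killed by all $D_{i,n,m}$ is constant.
\end{enumerate}
\end{proposition}
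\begin{proof}
(1) Elements of $\CZ$ are compatible with bijections of coloured sets and satisfy $F^S|_{y_s=0}=F^{S\setminus\{s\}}$, because the $M_f$ do. In a product $FG$, each $\eta_b$ is supplied by $F$, by $G$, or by both. Thus $(FG)_w$ is the sum of the $F_{w'}G_{w''}$, weighted by the multiplicity of $w$ in $w'*w''$. It follows that
\[
 (D_{i,n}(z)(FG))^S=(-1)^n\sum_{w',w''}\lambda(w'*w'')F_{w'}G_{w''},
\]
where the second entries of the letters of $w'$ and $w''$ add up to $n$. Only finitely many pairs are involved. Indeed, if a sequence with $\lambda\ne0$ occurs in $w'*w''$ and $F_{w'}G_{w''}\neq0$, then \eqref{eq:support} bounds the initial sums of $w'$ and $w''$ on both sides. By \eqref{eq:support} and Lemma~\ref{lem:qsh}, the pairs with $w'$ and $w''$ both nonempty contribute zero. What remains is the Leibniz rule.

The element $M_f$ has degree at most one in each $\eta_b$, so only sequences with $k=n$ and all $q_b=1$ contribute to $D_{i,n}(z)M_f$. Expanding in $|u_{b-1}|\ll|u_b|$ gives $\Res_{u_b}\bigl(u_b^r/(u_b-u_{b-1})\bigr)=[r\ge0]u_{b-1}^r$. Hence, for such a sequence with $r_1\ge0$,
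\[
 (-1)^n\lambda(w)=\Res_{u_2}\cdots\Res_{u_n}\bigl(u_1^{r_1}\cdots u_n^{r_n}\varpi(u)\bigr)\big|_{u_1=0}.
\]
Comparing with \eqref{eq:ell} and \eqref{eq:Lambda}, we get
\[
 (D_{i,n}(z)M_f)^S=\sum_{T\subseteq S}(\Lambda_{i,n}(z)f)(x_T)\,K(x_T)\,y_T .
\]
This gives the formula on generators. In particular, $D_{i,n,m}$ preserves $\CZ$ and is homogeneous.

(2) Let $F$ be homogeneous and nonconstant. Among all monomials in the $y_s$ which occur in some component of $F$, choose one involving the largest number of distinct variables. Write it as $y_s^ny^\nu$, where $n\geq1$, the monomial $y^\nu$ has support $S$, and $s\notin S$. Let $c(x_s,x_S)\ne0$ be its coefficient, and put $i=i_s$. By maximality, $y^\nu$ does not occur in $F_w$ if $w$ has at least two letters. So the coefficient of $y^\nu$ in $(D_{i,n}(z)F)^S$ is $(-1)^{n-1}n\,c(z,x_S)\ne0$.
\end{proof}

\subsection{The upper bound}
Let $\mathfrak L$ be the Lie algebra of derivations of $\CZ$ generated by the $D_{i,n,m}$, and let $\epsilon:\CZ\to\Q$ be the augmentation. For $D\in\mathfrak L$, the functional $\epsilon D$ vanishes on $\Q\oplus\fm^2$. It is therefore determined by the functional $f\mapsto\epsilon(DM_f)$, which is an element of $\mathbf V$. Let $\CC'\subseteq\mathbf V$ be the space of elements obtained in this way, and put
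\[
 \ch\CC'=\sum_{\dd\neq0} t^{\chi(\dd,\dd)}\Hilb(\CC'_\dd)X^\dd .
\]

\begin{proposition}\label{prop:upper}
We have $\CC'\subseteq\CC$ and $\ch\CZ\le\Exp(\ch\CC')$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:der}(1) and \eqref{eq:comm}, each $D\in\mathfrak L$ acts on the $M_f$ through the transpose of a finite sum of modes $a_{(m)}$ with $a\in\CC$. The functional $f\mapsto\epsilon(DM_f)$ is the corresponding sum of the $a_{(m)}\mathbf 1$. Each of these is zero or a multiple of some $\partial^ka$. So $\CC'\subseteq\CC$.

The graded dual $\CZ^\vee$ is a right $U(\mathfrak L)$-module. The derivations strictly lower the dimension vector. By Proposition~\ref{prop:der}(2) and induction, every nonzero homogeneous element of $\CZ$ is sent to a nonzero constant by some product of them. Hence $\CZ^\vee=\epsilon\,U(\mathfrak L)$.

Let $\mathfrak L_0=\{D\in\mathfrak L:\epsilon D=0\}$. It is a graded Lie subalgebra, and $\mathfrak L/\mathfrak L_0\cong\CC'$. Choose an ordered homogeneous basis of $\mathfrak L$ in which a basis of $\mathfrak L_0$ comes first. By the PBW theorem, $\CZ^\vee$ is spanned by the elements $\epsilon D_1\cdots D_r$, where $D_1\cdots D_r$ is an ordered monomial in the remaining basis vectors. These are counted by $\Exp(\ch\CC')$.
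\end{proof}

\section{Proof of the presentation of affinized BPS cohomology}\label{sec:proof}

\subsection{Comparison of the bounds}
\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:vertex}]
Propositions~\ref{prop:upper}, \ref{prop:C} and \ref{prop:ann} give
\[
 \CC'_\dd\subseteq\CC_\dd\subseteq I_\dd^\perp\subseteq\Ann(v_\dd)^\perp .
\]
By Theorem~\ref{thm:quoted}(1), $R_\dd/\Ann(v_\dd)$ embeds in $\gh_\dd$. By Theorem~\ref{thm:quoted}(2), we obtain
\begin{equation}\label{eq:chain}
 \Hilb(\CC'_\dd)\le\Hilb(\CC_\dd)\le\Hilb(R_\dd/I_\dd)\le\Hilb(R_\dd/\Ann(v_\dd))\le\frac{t^{p_Q(\dd)}A_{Q,\dd}(t^{-1})}{1-t}.
\end{equation}
Since $p_Q(\dd)+\chi(\dd,\dd)=1$, this implies $\ch\CC'\le\mathbb A$. Lemma~\ref{lem:lower} and Proposition~\ref{prop:upper} now give
\begin{equation}\label{eq:squeeze}
 \Exp(\mathbb A)\le\ch\CZ\le\Exp(\ch\CC')\le\Exp(\mathbb A).
\end{equation}
As $\Exp$ is injective, $\ch\CC'=\mathbb A$, and all terms of \eqref{eq:chain} are equal. Therefore
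\[
 \CC'_\dd=\CC_\dd=I_\dd^\perp,\qquad\Ann(v_\dd)=I_\dd,\qquad R_\dd\cap v_\dd=\gh_\dd .
\]
This proves both theorems for $\theta=0$. The general case follows from Theorem~\ref{thm:quoted}(4).
\end{proof}

\subsection{Abelianization, framing and additional arrows}
If $\theta$ is generic for $\dd$, Theorem~\ref{thm:main}, Theorem~\ref{thm:quoted}(5) and Poincar\'e duality give an isomorphism of rings
\begin{equation}\label{eq:smooth}
 R_\dd/I_\dd\cong\HO^*(\FM_\dd^\theta).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:martin}]
Let $I^{\rm ab}\subseteq P_\dd$ be the ideal \eqref{eq:I} for $Q^{\rm ab}$ and the dimension vector $(1,\dots,1)$. Its words are the orderings of the variables. They give the same polynomials $\pi_b$ as for $Q$, and their numerators are $1$. Since $Q$ has no loops, $N_\ii=\Delta_\dd^2$. Hence $I_\dd=\{f\in R_\dd:\Delta_\dd^2f\in I^{\rm ab}\}$.

If $Q^{\rm ab}$ is disconnected, both $I^{\rm ab}$ and $J_\dd$ are the unit ideal. Otherwise, by \eqref{eq:smooth}, $P_\dd/I^{\rm ab}$ is the cohomology of the product of $\mathrm B\Gm$ with a smooth toric quiver variety. By Hausel--Sturmfels \cite[Theorem~1.1]{HS}, the cohomology of this variety is generated by the first Chern classes $x_{j,s}-x_{i,r}$ of the arrows, subject to the linear relations given by cycles and the monomial relations given by cuts. Thus $I^{\rm ab}=J_\dd$.
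\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nakajima}]
Add a vertex $\infty$ with $w_i$ arrows to each $i$, and put $\dd'=\dd+\alpha_\infty$. For generic $\theta$ we have $\FM^\theta_{\dd'}=\CN(\dd,\mathbf w)\times\mathrm B\Gm$. By \eqref{eq:smooth}, the Kirwan map is surjective, and $f$ lies in its kernel exactly when $f(x-x_\infty)\in I_{\dd'}$. The conditions in the corollary are those of \eqref{eq:I} for the words which begin with $\infty$. Let $I'\supseteq I_{\dd'}$ be the translation-invariant ideal defined by these words alone. We must show that $I'=I_{\dd'}$.

In an element \eqref{eq:span} of $\CC_{\dd'}$, the generator $e^{\alpha_\infty}$ occurs once. Skew-symmetry expresses $e^{\alpha_\infty}_{(m)}a$ as a combination of the $\partial^j(a_{(m+j)}e^{\alpha_\infty})$ with $j\geq 0$. Together with \eqref{eq:comm}, this shows that $\CC_{\dd'}$ is spanned by the elements \eqref{eq:span} with $\ell^1=e^{\alpha_\infty}$. By the proof of Proposition~\ref{prop:C}, these are derivatives of functionals $\xi_{\ii,g}$ whose word begins with $\infty$. They therefore kill $I'$. By Theorem~\ref{thm:vertex}, $I'\subseteq I_{\dd'}$.
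\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
Adding an arrow divides each $\Omega_\ii$ by a polynomial. By \eqref{eq:xi}, this can only enlarge $I_\dd^\perp$. So the new ring $R_\dd/I_\dd$ surjects onto the old one. Both ideals are translation invariant, so both rings are polynomial rings in $\sum x_{i,r}$ over their translation-invariant subrings. After dividing by this element, we obtain a graded surjection between rings whose Hilbert series are the respective polynomials $t^{p_Q(\dd)}A_{Q,\dd}(t^{-1})$.
\end{proof}

\begin{example}
For the Jordan quiver, $\Omega_\ii=\varpi(x_1,\dots,x_n)$. Apply the argument of Lemma~\ref{lem:residue} to Corollary~\ref{cor:nakajima}, before and after cancelling common factors. It shows that the cohomology ring of the Gieseker variety $\CN(n,r)$ is the image of the symmetric polynomials in
\[
 \Q[x_1,\dots,x_n]\big/\bigl(x_1^r,\ x_2^r(x_2-x_1),\ \dots,\ x_n^r(x_n-x_{n-1})\bigr).
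\]
For $r=1$ this is the cohomology ring of the Hilbert scheme of $n$ points in $\BC^2$.
\end{example}

\section{The Lie bracket from the zastava algebra}\label{sec:bracket}

\subsection{Polynomial generators}
Choose an ordered family of homogeneous elements $f_k$ giving a basis of $\bigoplus_{\dd\ne0}R_\dd/I_\dd$.

\begin{lemma}\label{lem:free}
The algebra $\CZ$ is the polynomial algebra on the $M_{f_k}$. The map $f\mapsto M_f$ induces an isomorphism $\bigoplus_{\dd\ne0}R_\dd/I_\dd\cong\fm/\fm^2$.
\end{lemma}
\begin{proof}
Since $\CC'_\dd=I_\dd^\perp$, there are $D_k\in\mathfrak L$ with $\epsilon(D_kM_{f_l})=\delta_{kl}$. Suppose that the $M_{f_k}$ satisfy a nonzero polynomial relation, and let $r$ be the least degree of its monomials. The functionals $\epsilon D_{k_1}\cdots D_{k_r}$ kill $\fm^{r+1}$ and extract nonzero multiples of the coefficients of degree $r$. This is a contradiction. So the $M_{f_k}$ generate a polynomial algebra. Its character is $\Exp(\mathbb A)$, so it equals $\CZ$ by \eqref{eq:squeeze}.

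If $f\in I_\dd$, then $\epsilon(D_kM_f)=0$ for all $k$. Thus $M_f$ has no linear term in these generators, that is, $M_f\in\fm^2$.
\end{proof}

\subsection{Difference operators}
Let $\Gm$ rescale all arrows of $\overline Q$ with the same weight, denoted $\hbar/2$, and let $\CA^\hbar$ be the equivariant Hall algebra. Since $\CA$ lies in even degrees, $\CA^\hbar$ is free over $\Q[\hbar]$ and $\CA^\hbar/\hbar=\CA$. As in \cite{DH}, the second factor of a product is the subobject, and the product is twisted by $(-1)^\chi$. Pushforward to $[V_\dd/G_\dd]$ is then an algebra map $\iota:\CA^\hbar\to\bigoplus_\dd R_\dd[\hbar]$ for the shuffle product \cite{SV13,YZ}
\[
 (F*G)(x)=\sum_{x=x'\sqcup x''}F(x')G(x'')\,\zeta(x';x'').
\]
Here $\zeta$ is multiplicative in each argument, and for single variables $x',x''$ of colours $i,j$,
\[
 \zeta(x';x'')=\Bigl(\frac{x'-x''-\hbar}{x'-x''}\Bigr)^{\delta_{ij}}\bigl(x''-x'-\tfrac\hbar2\bigr)^{n_{ij}}\bigl(x'-x''+\tfrac\hbar2\bigr)^{n_{ji}}.
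\]
The pushforward of the equivariant class $v_\dd$ is the Euler class of $\mathfrak{gl}^0_\dd$ with weight $\hbar$. Therefore
\begin{equation}\label{eq:push}
 \hbar\,\iota(f\cap v_\dd)=f\prod_i\prod_{r,s=1}^{d_i}(x_{i,r}-x_{i,s}+\hbar).
\end{equation}

We use a version of the homomorphism of \cite{GKLO} from shuffle algebras to difference operators; see also \cite{JN,MW}. For a coloured set $S$ and $\nu\in\N^S$, let $x^{[\nu]}$ be the collection of strings $x_s,x_s+\hbar,\dots,x_s+(\nu_s-1)\hbar$. Let $\mathcal D_S$ be the left $\Q(x_S,\hbar)$-vector space with basis $\mathsf s^\nu$, $\nu\in\N^S$, with multiplication
\[
 \phi(x)\mathsf s^\nu\cdot\phi'(x)\mathsf s^{\nu'}=\phi(x)\,\phi'(x+\hbar\nu)\,\zeta\bigl(x^{[\nu]};(x+\hbar\nu)^{[\nu']}\bigr)\,\mathsf s^{\nu+\nu'}.
\]
These values of $\zeta$ are finite and nonzero, since within one string $x'-x''$ is a negative integer multiple of $\hbar$. The product is associative because $\zeta$ is multiplicative. The map
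\[
 \Gamma(F)=\sum_\nu F(x^{[\nu]})\,\mathsf s^\nu\qquad(F\in R_\dd[\hbar]),
\]
where $x^{[\nu]}$ has type $\dd$, is an algebra map. Indeed, $\zeta$ vanishes when $x'=x''+\hbar$ have the same colour. So only the splittings in which the first factor receives an initial segment of each string contribute to $(F*G)(x^{[\nu]})$.

Put $y_s=\hbar\,\mathsf s^{\{s\}}$. Ordered monomials in the $y_s$ form a basis of $\mathcal D_S$. We have $y_sx_t=(x_t+\delta_{st}\hbar)y_s$ and, for $s\ne t$,
\[
 y_sy_t=\frac{\zeta(x_s;x_t)}{\zeta(x_t;x_s)}\,y_ty_s=\Bigl(1+\hbar\,\frac{2\delta_{i_si_t}-m_{i_si_t}}{x_t-x_s}+O(\hbar^2)\Bigr)y_ty_s .
\]
Let $\mathcal D_S^\circ$ be the span of these monomials over the rational functions without a pole along $\hbar=0$. It is a subalgebra, and $\mathcal D^\circ_S/\hbar=\Q(x_S)[y_s:s\in S]$ with the Poisson bracket \eqref{eq:poisson}.

The polynomial \eqref{eq:push} vanishes on $x^{[\nu]}$ if some $\nu_s\ge2$. For a subset $T\subseteq S$ we have $\hbar^{|T|}\mathsf s^T=\prod_{s<t}\zeta(x_s;x_t)^{-1}y_T$, with $s,t\in T$. It follows that
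\begin{equation}\label{eq:limit}
 \hbar\,\Gamma\iota(f\cap v_\dd)\in\mathcal D_S^\circ,\qquad\hbar\,\Gamma\iota(f\cap v_\dd)\equiv M_f^S\pmod\hbar .
\end{equation}

\subsection{Comparison of the brackets}
\begin{proof}[Proof of Theorem~\ref{thm:bracket}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:free}, the map $\gh\to\fm/\fm^2$ is a well-defined linear isomorphism. Let $b_k\in\CA^\hbar$ be the cap product of $f_k$ with the equivariant reduced class. By Theorem~\ref{thm:quoted}(3) and the graded Nakayama lemma, ordered monomials in the $b_k$ form a $\Q[\hbar]$-basis of $\CA^\hbar$. Write
\[
 [b_k,b_l]=\sum\gamma_{j_1\dots j_r}(\hbar)\,b_{j_1}\cdots b_{j_r}.
\]
Since $\gh$ is a Lie subalgebra of $\CA$, the $\gamma_j(0)$ are its structure constants. Put $B_k=\hbar\,\Gamma\iota(b_k)$. Then
\[
 \hbar^{-1}[B_k,B_l]=\sum\hbar^{1-r}\gamma_{j_1\dots j_r}(\hbar)\,B_{j_1}\cdots B_{j_r}.
\]
By \eqref{eq:limit}, the left side lies in $\mathcal D^\circ_S$. By Lemma~\ref{lem:free}, the finitely many monomials on the right are linearly independent over $\Q$ modulo $\hbar$ when $S$ is large. Hence none of the coefficients $\hbar^{1-r}\gamma_{j_1\dots j_r}$ has a pole. These coefficients do not depend on $S$. Reducing modulo $\hbar$ for every $S$, we find that $\{M_{f_k},M_{f_l}\}$ lies in $\fm$ and is congruent to $\sum_j\gamma_j(0)M_{f_j}$ modulo $\fm^2$. The Leibniz rule completes the proof.
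\end{proof}

\section{Central deformations and a counterexample for 2-Calabi--Yau categories}\label{sec:2CY}

\subsection{Central deformations}
Theorem~\ref{thm:main} also holds, with the same ideal, for a deformed preprojective algebra $\Pi_Q^\lambda$ with $\lambda\cdot\dd=0$. For this extension we do use the main results of \cite{DH}. Generation is proved in \cite[\S11.5]{DH}. That proof also shows that $f$ annihilates the reduced class exactly when $\Delta_\dd f$ vanishes on the smooth stack of the quiver with legs. By the proof of \cite[Proposition~11.2]{DH}, this condition does not depend on $\lambda$.

\subsection{Failure of generation}
Davison and Hennecart ask whether
\begin{equation}\label{eq:question}
 \HO^*(\FM)\cap[\FM]^{\rm rd}=\operatorname{Prim}\HO^{\rm BM}_*(\FM)
\end{equation}
for the moduli stack of a $2$-Calabi--Yau abelian category with a good moduli space, under geometric assumptions such as those of \cite{DHSM}. Here primitivity refers to the factorisation coproduct.

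Let $Q$ have two vertices $0$ and $1$, a loop $c$ at $0$, and two arrows $a_1,a_2:0\to1$. Put
\[
 \sigma=c^2-c+a_1^*a_1 .
\]
Let $\mathcal S$ be the category of finite-dimensional $\Pi_Q$-modules $E$ such that $\sigma$ is invertible on $E_0$. Since $\det\sigma$ is multiplicative in exact sequences, $\mathcal S$ is a Serre subcategory. Its moduli stack is the preimage of the principal open set $\{\det\sigma\ne0\}$ of the good moduli space of $\Pi_Q$-modules. It therefore inherits the $2$-Calabi--Yau structure and the geometric assumptions.

\begin{theorem}\label{thm:counter}
The equality \eqref{eq:question} fails for the stack $\FM$ of objects of $\mathcal S$ of dimension $\dd=(1,2)$.
\end{theorem}
\begin{proof}
We have $p_Q(\dd)=1$, so $[\FM]^{\rm rd}$ has degree $-2$. We compare the two sides in degree $-1$.

A module of dimension $\dd$ consists of scalars $c,c^*$ and maps $A=(a_1,a_2):\BC^2\to E_1$ and $B=(a_1^*,a_2^*):E_1\to\BC^2$ with $AB=0$. The invariant functions are generated by $c$, $c^*$ and the entries of $BA$, and $BA$ can be any square-zero matrix. So the reduced good moduli space is $\BC^2\times(\BC^2/{\pm1})$, with $a_1^*a_1=uv$ in suitable coordinates $u,v$ on the second factor. The good moduli space of $\FM$ is thus
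\[
 \mathcal M=\{(c,c^*,u,v)\in\BC^4:c^2-c+uv\ne0\}/{\pm1}.
\]
The polynomial $c^2-c+uv$ is irreducible, so $\dim\HO^1(\mathcal M)\le1$. Let $p:\FM\to\mathcal M$ be the projection. By Luna's slice theorem, the stalk of $R^kp_*\Q$ at a semisimple module $E$ is $\HO^k(\mathrm B\operatorname{Aut}E)$. Hence $p_*\Q=\Q$ and $R^1p_*\Q=0$, so $\dim\HO^1(\FM)\le1$. The left side of \eqref{eq:question} therefore has dimension at most one in degree $-1$.

For the right side we use three properties of the BPS sheaf of the tripled quiver, recalled in \cite[\S\S3.2, 3.3 and Theorem~3.3]{DH}. First, its shift is a direct summand of the complex which computes Borel--Moore homology. Second, it is supported where the additional loop has a single eigenvalue. These two properties persist over $\mathcal M$, and they show that BPS cohomology embeds in the primitive subspace. Third, by Toda's theorem, it is the direct image of the BPS sheaf for any stability condition.

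Choose the generic stability for which stable modules are those generated by $E_0$. For such a module $A$ is invertible, so $B=0$. The stable moduli space is $\BC^2$, its BPS sheaf is constant, and it maps isomorphically onto $\BC^2\times\{0\}$. The BPS cohomology of $\FM$ is consequently
\[
 \HO^{*+2}\bigl(\{(c,c^*)\in\BC^2:c\ne0,1\}\bigr).
\]
This has dimension two in degree $-1$.
\end{proof}

The classes that are missed in this example are not pure. We do not know whether \eqref{eq:question} holds for all $2$-Calabi--Yau categories with proper good moduli spaces.

\begin{thebibliography}{DHKSV}
\small
\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. \textbf{23} (2019).
\bibitem[Dav]{Dav} B.~Davison, \emph{The integrality conjecture and the cohomology of preprojective stacks}, arXiv:1602.02110.
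\bibitem[DH]{DH} B.~Davison, L.~Hennecart, \emph{Tautological generation of preprojective BPS cohomology}, arXiv:2611.16036.
\bibitem[DHKSV]{DHKSV} B.~Davison, L.~Hennecart, T.~Kinjo, O.~Schiffmann, E.~Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.
\bibitem[DHSM]{DHSM} B.~Davison, L.~Hennecart, S.~Schlegel Mejia, \emph{BPS algebras and generalised Kac--Moody algebras from 2-Calabi--Yau categories}, arXiv:2303.12592.
\bibitem[DM]{DM} B.~Davison, S.~Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. \textbf{221} (2020).
\bibitem[DoM]{DoM} V.~Dotsenko, S.~Mozgovoy, \emph{DT invariants from vertex algebras}, arXiv:2108.10338.
\bibitem[FKMM]{FKMM} M.~Finkelberg, A.~Kuznetsov, N.~Markarian, I.~Mirkovi\'c, \emph{A note on a symplectic structure on the space of $G$-monopoles}, Comm. Math. Phys. \textbf{201} (1999).
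\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[GKLO]{GKLO} A.~Gerasimov, S.~Kharchev, D.~Lebedev, S.~Oblezin, \emph{On a class of representations of the Yangian and moduli space of monopoles}, Comm. Math. Phys. \textbf{260} (2005).
\bibitem[HP]{HP} T.~Hausel, N.~Proudfoot, \emph{Abelianization for hyperk\"ahler quotients}, Topology \textbf{44} (2005), 231--248.
\bibitem[HS]{HS} T.~Hausel, B.~Sturmfels, \emph{Toric hyperk\"ahler varieties}, Doc. Math. \textbf{7} (2002).
\bibitem[Hof]{Hof} M.~Hoffman, \emph{Quasi-shuffle products}, J. Algebraic Combin. \textbf{11} (2000).
\bibitem[HMSW]{HMSW} J.~Hu, A.~Mathas, L.~Shi, B.~Webster, \emph{The center conjecture for cyclotomic Hecke algebras and cohomology of quiver varieties}, arXiv:2610.25101.
\bibitem[Hua]{Hua} J.~Hua, \emph{Counting representations of quivers over finite fields}, J. Algebra \textbf{226} (2000).
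\bibitem[JN]{JN} S.~Jindal, A.~Negu\c t, \emph{The loop-nilpotent cohomological Hall algebra}, arXiv:2607.23544.
\bibitem[Joy]{Joy} D.~Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.
\bibitem[Kac]{Kac} V.~Kac, \emph{Vertex algebras for beginners}, 2nd ed., Amer. Math. Soc., 1998.
\bibitem[Mar]{Mar} S.~Martin, \emph{Symplectic quotients by a nonabelian group and by its maximal torus}, arXiv:math/0001002.
\bibitem[MN]{MN} K.~McGerty, T.~Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. \textbf{212} (2018).
\bibitem[MW]{MW} D.~Muthiah, A.~Weekes, \emph{Coulomb branches, quantized zastavas, Kac polynomials, and shuffle algebras}, arXiv:2607.24711.
\bibitem[Nak]{Nak} H.~Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001).
\bibitem[Neg]{Neg} A.~Negu\c t, \emph{Moduli of flags of sheaves and their K-theory}, Algebr. Geom. \textbf{2} (2015).
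\bibitem[OAI]{OAI} OpenAI, \emph{The equivariant cohomological Hikita conjecture for arbitrary quivers}, preprint, September 2026, github.com/openai/math.
\bibitem[SV13]{SV13} O.~Schiffmann, E.~Vasserot, \emph{Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbf A^2$}, Publ. Math. IH\'ES \textbf{118} (2013).
\bibitem[SV26]{SV26} O.~Schiffmann, E.~Vasserot, \emph{On the pure part of the cohomology of character varieties}, arXiv:2611.18560.
\bibitem[YZ]{YZ} Y.~Yang, G.~Zhao, \emph{The cohomological Hall algebra of a preprojective algebra}, Proc. Lond. Math. Soc. \textbf{116} (2018).
\end{thebibliography}
\end{document}
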